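# Bubble trees for the matrix Calogero–Moser derivative nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite-time blow-up for the focusing Calogero–Moser derivative NLS with values in $d\times N$ matrices, a mass-critical integrable system. The scalar equation is known to have no bubble trees.

We show that bubble trees form as soon as $N\ge2$. Every smooth blow-up solution, of any mass, is the sum of a rational function and a function that stays smooth up to the blow-up time. At most $N$ poles collapse onto any one point. Each does so either at a rate $(T-t)^{2k}$ along a polynomial trajectory, or faster than every power. Conversely, any $m\le N$ such rates and trajectories ending at one point are realized by a smooth solution. In particular, finite-time bubble towers of height $N$ exist, and towers of height $N+1$ do not. The main step turns the hierarchy of conservation laws into smoothness of a tau function.

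## 1. Introduction

The subject of this paper is the Cauchy problem

$$i\partial_tU+\partial_{xx}U+2U\,D_+(U^*U)=0,\qquad U(0)=U_0,\tag{MCM}$$

where $U(t,x)\in\mathbb C^{d\times N}$, $x\in\mathbb R$, $D=-i\partial_x$, $D_+=D\Pi$, and $\Pi$ projects onto positive frequencies. Our aim is to describe the finite-time singularities of its smooth solutions.

For $d=N=1$, (MCM) is the Calogero–Moser derivative NLS of Abanov, Bettelheim and Wiegmann [1]. The matrix equation is a reduction of the system introduced by Sun [20], who found its Lax pair and an explicit formula. For $d=1$ it couples $N$ scalar fields:

$$i\partial_tu_j+\partial_{xx}u_j+2\sum_{k=1}^Nu_kD_+(\overline{u_k}u_j)=0.$$

The Lax pair is

$$L_Uf=Df-U\Pi(U^*f),\qquad P_Uf=i\partial_{xx}f+2U\partial_x\Pi(U^*f),$$

and (MCM) reads $\partial_tU=P_UU$.

The flow conserves the mass $M(U)=\int|U|^2dx$, where $|U|^2=\operatorname{tr}U^*U$. It is invariant under translations, multiplication on either side by constant unitary matrices, and the maps

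$$U\mapsto\lambda^{-1/2}U(\lambda^{-2}t,\lambda^{-1}x),\qquad U\mapsto e^{i\nu x-i\nu^2t}U(t,x-2\nu t).$$

A function is *chiral* if its Fourier support lies in $[0,\infty)$. The scalar ground state is the static solution

$$\mathcal R(x)=\frac{\sqrt2}{x+i},\qquad M(\mathcal R)=2\pi.$$

We recall what is known in the scalar case. Gérard and Lenzmann [5] proved global existence for chiral $H^1$ data of mass at most $2\pi$. Killip, Laurens and Vişan [12] treated chiral $L^2$ data of mass below $2\pi$. K. Kim, T. Kim and Kwon [13] constructed smooth chiral solutions blowing up at the rate $(T-t)^2$. Jeong and T. Kim [10] obtained every rate $(T-t)^{2k}$ without chirality.

T. Kim and Kwon [14] proved soliton resolution and showed that *no bubble tree* forms: one bubble never concentrates inside another. Jeong, K. Kim, T. Kim and Kwon [11] proved that a smooth single-bubble solution has either a rate $(T-t)^{2k}$ or a super-polynomial rate, and they left the multi-bubble case open. On the torus, Chen and Lenzmann [3] classified blow-up for finite-gap data, and again the bubbles sit at distinct points. See also [6] for the quantization of the lost mass, and [21] for a conditional resolution of chiral $L^2$ solutions.

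We know of no corresponding blow-up theory for the coupled system. We show that the exclusion of bubble trees fails there, and we find the rule that replaces it.

Write $H^\infty=\bigcap_sH^s(\mathbb R)$. A *smooth solution* on an interval $I$ is a solution in $C(I;H^\infty)$. A smooth solution on $[0,T)$, $T<\infty$, *blows up* if it has no extension in $C([0,T];H^\infty)$.

**Theorem 1.1 (Classification).** *Let $U$ be a smooth solution of (MCM) that blows up at time $T$. There are a finite nonempty set $S\subset\mathbb R$, integers $m_a$ with*

$$1\le m_a\le N\qquad(a\in S),$$

*and a decomposition $U=W+\sum_{a\in S}B_a$ on some interval $[T_1,T)$ with the following properties.*

*(1) (Smooth radiation) $W\in C^\infty([T_1,T];H^\infty)$ and $M(U)=M(W(T))+2\pi\sum_am_a$.*

*(2) (Bubbles) For each $a\in S$ there are poles $z_j(t)=x_j(t)-i\lambda_j(t)\to a$, with $\lambda_j>0$ and $1\le j\le m_a$, such that, for any fixed ordering of the poles,*

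$$B_a(t,x)=\sum_{j=1}^{m_a}\frac1{\sqrt{\lambda_j}}\,\mathcal R\Big(\frac{x-x_j}{\lambda_j}\Big)\Big(\prod_{l<j}\frac{x-\bar z_l}{x-z_l}\Big)v_j(t),\qquad v_j(t)\in\mathbb C^{d\times N}.\tag{1.1}$$

*The matrix $\sum_jv_j^*v_j$ converges to an orthogonal projection of rank $m_a$. If $d=1$, then $v_jv_l^*\to\delta_{jl}$. Uniformly near $(T,a)$,*

$$|U(t,x)|^2=\sum_{j=1}^{m_a}\frac{2\lambda_j}{(x-x_j)^2+\lambda_j^2}+O(1).\tag{1.2}$$

*(3) (Rates) Each pole is either* quantized, *meaning that*

$$z_j(t)=q_j(T-t)-i\ell_j(T-t)^{2k_j}+o\big((T-t)^{2k_j}\big)\tag{1.3}$$

*for some integer $k_j\ge1$, some $\ell_j>0$ and some real polynomial $q_j$, or* exotic, *meaning that $\lambda_j(t)=O((T-t)^K)$ for all $K$. If all poles at $a$ are quantized, the $v_j(t)$ converge.*

*(4) (Norms) For integers $s\ge1$, $\|U(t)\|_{\dot H^s}\sim\lambda_{\min}(t)^{-s}$, where $\lambda_{\min}$ is the smallest of all the scales.*

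At a given point, quantized poles obey no further restriction.

**Theorem 1.2 (Construction).** *Let $1\le m\le N$. For $1\le j\le m$, choose an integer $k_j\ge1$, a number $\ell_j>0$, and a real polynomial $q_j$ with $q_j(0)=0$. Let $K>2\max_jk_j$ and $\delta>0$. There is a smooth solution of (MCM) with $M(U)<2\pi m+\delta$ that blows up at a finite time $T$, with $S=\{0\}$, $m_0=m$, and*

$$z_j(t)=q_j(T-t)-i\ell_j(T-t)^{2k_j}+O\big((T-t)^K\big).$$

*It has only one nonzero row, and it becomes chiral after a Galilean boost.*

**Corollary 1.3 (Bubble towers).** *Let $d=1$, let $k_1>\dots>k_N\ge1$ be integers, and put $\lambda_j(t)=\ell_j(T-t)^{2k_j}$ with $\ell_j>0$. For some $T>0$ there is a smooth solution $(u_1,\dots,u_N)$ on $[0,T)$ such that*

$$u_j(t)-\frac1{\sqrt{\lambda_j(t)}}\,\mathcal R\Big(\frac{\cdot}{\lambda_j(t)}\Big)\to w_j\quad\text{in }L^2\text{ as }t\to T,$$

*with $w_j\in H^\infty$. No smooth solution concentrates more than the mass $2\pi N$ at one point in finite time.*

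### Comments on Theorems 1.1 and 1.2

*1. Method and novelties.* We use the nonlinear variables $U_k=L_U^kU$, whose $L^2$ norms are conserved at any mass. Their use in blow-up analysis is due to Jeong and Kim [10]; see also [11]. In those works they enter a modulation analysis near one soliton. Here they control the derivatives of a tau function, with no closeness to a soliton assumed. The algebra of minors behind this is that of Sato's theory of the KP hierarchy [18]. The new point is an estimate: $n$ derivatives of the tau function involve only minors of size $O(\sqrt n)$, and this forces smoothness through the singularity.

*2. Bubble trees.* Bubble $l$ lies inside bubble $j$ when $k_l>k_j$ and $q_l(s)-q_j(s)=O(s^{2k_j})$. Every rooted tree with at most $N$ vertices therefore occurs. Indeed, give a vertex of depth $h\ge0$ the exponent $k=h+1$, and give the children of $j$ the centers $q_j(s)+cs^{2k_j}$ with distinct constants $c$.

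For comparison, finite-time towers were constructed for equivariant wave maps in [9, 16]. Infinite-time towers were constructed for wave maps in [8] and for Schrödinger maps in [22].

*3. Bubbles of higher degree.* Several poles may share a scale and a center. For $d=1$ and orthonormal $v_j$, the function (1.1) with frozen parameters is an exact static solution of mass $2\pi m_a$. To see this, let $\theta=\prod_j\frac{x-\bar z_j}{x-z_j}$. Then $B_a(x)B_a(y)^*=i(1-\theta(x)\overline{\theta(y)})/(x-y)$, and Cauchy's formula gives $L_{B_a}B_a=0$.

*4. The scalar equation.* For $N=1$, Theorem 1.1 removes the single-bubble hypothesis from the classification of smooth solutions in [11]. Theorem 1.2 then gives chiral solutions with the rates of [10].

*5. What remains open.* We do not decide whether exotic poles occur. Our construction prescribes the behavior at one singular point only.

### Strategy of the proof

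The functions $G_{jk}=\Pi(U_j^*U_k)$ are holomorphic in the upper half-plane, and the conservation laws bound them by $O(1/\operatorname{Im}z)$. They are matrix elements of the resolvent of $x+2tL_{U(0)}$, a whole-line version of the operator in the explicit formulas of [4, 12]. They are therefore defined for all real $t$.

They solve a Riccati system, which has a tau function with $i\partial_z\log\tau=\operatorname{tr}G_{00}$. We prove that $\tau$ and $\tau U$ are smooth up to $t=T$. The Riccati system also bounds the order of the real zeros of $\tau$ by $N$. Dividing $\tau U$ by $\tau$ gives the decomposition.

The function $\tau$ has no zeros in the upper half-plane on *either* side of $T$, and this restricts the Puiseux expansions of the poles. A two-sided sign argument was used for simple analytic eigenvalues in [3]. For colliding poles we adapt an argument from the local theory of stable polynomials [2, 15].

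For Theorem 1.2, we apply a binary Darboux transformation [17] to a small solution. The poles are then the eigenvalues of a formal matrix series $H(t)-\frac i2\beta(t)^*\beta(t)$, with $H$ Hermitian and $\beta$ a row. We show that the finite jets of $H$ and $\beta$ can be prescribed.

### Organization of the paper

Section 2 collects the identities of the Lax pair. Section 3 constructs the tau function, and Section 4 proves Theorem 1.1. Section 5 reduces Theorem 1.2 to Lemma 5.4, which is proved in Section 6.

## 2. Notation and preliminaries

A prime denotes $\partial_x$, and $f^*$ is the pointwise conjugate transpose. Operators act on matrices column by column. We write

$$f^\dagger g=\int f^*g\,dx,\qquad \operatorname{Im}A=\frac{A-A^*}{2i},\qquad \mathcal X=\{f\in H^\infty:xf\in H^\infty\}.$$

The chiral functions in $H^\infty$ form an algebra $H^\infty_+$. We identify $\Pi f$ with its extension $\frac1{2\pi i}\int\frac{f(x)}{x-z}dx$ to the upper half-plane $\mathbb C_+$. We have

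$$(\Pi f)^*=(1-\Pi)f^*,\qquad x\Pi f-\Pi(xf)=\frac i{2\pi}\int f\,dx.\tag{2.1}$$

We use three classical facts.

**(A) Malgrange preparation and division** [7, Theorems 7.5.5–7.5.6]. Let $f(t,x)$ be smooth and complex-valued near $0$, and let $f(0,\cdot)$ vanish at $0$ to order exactly $m$. Then $f=ep$ near $0$. Here $e$ is smooth and nonvanishing, and $p$ is a monic polynomial in $x$ with coefficients smooth in $t$ and $p(0,x)=x^m$. Every smooth $g$ can be written near $0$ as $hp+r$, with $h,r$ smooth and $r$ a polynomial in $x$ of degree less than $m$. The Taylor series of $p$ is the unique Weierstrass polynomial of the Taylor series of $f$.

**(B) Continuity of roots** [19, Appendix A]. If two monic polynomials of degree $m$ have bounded coefficients differing by $O(\eta)$, their roots can be matched within $O(\eta^{1/m})$.

**(C) Newton–Puiseux.** A monic polynomial over $\mathbb C[[s]]$ splits into linear factors over $\mathbb C[[s^{1/\kappa}]]$ for some integer $\kappa\ge1$.

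For the rest of this section, $U$ is a smooth solution, $L=L_U$ and $P=P_U$. A *linear wave* of $U$ is a function $f\in C^1(I;H^\infty)$ with $\partial_tf=Pf$. In particular, $U$ itself is a linear wave.

**Proposition 2.1 (Lax pair and hierarchy).** *We have $\partial_tL=[P,L]$. The operators $L$ and $P$ preserve $\mathcal X$, and on $\mathcal X$,*

$$[x,L]=i-\frac i{2\pi}UU^\dagger,\qquad[x,P]=2L.\tag{2.2}$$

*If $f,g$ are linear waves, then $Lf$ is a linear wave and $f^\dagger g$ is constant. In particular, the variables $U_k=L^kU$, $k\ge0$, satisfy*

$$\|U_k(t)\|_{L^2}=\|U_k(0)\|_{L^2}.\tag{2.3}$$

*Proof.* Put $\rho=U^*U$ and $G=\Pi\rho$, so that $\rho=G+G^*$ and $\partial_tU=iU''+2UG'$. Regard functions as multiplication operators. The Leibniz rule gives

$$[\partial_x^2,U\Pi U^*]=U''\Pi U^*-U\Pi (U'')^*+2[\partial_x,U\partial_x\Pi U^*],$$

$$[U\partial_x\Pi U^*,U\Pi U^*]=U\Pi\rho'\Pi U^*.$$

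Hence

$$[P,L]=-iU''\Pi U^*+iU\Pi (U'')^*-2U\Pi\rho'\Pi U^*.$$

Since $G'$ is chiral, $\Pi\rho'\Pi=G'\Pi+\Pi (G')^*$. The right side is therefore $-(\partial_tU)\Pi U^*-U\Pi(\partial_tU)^*=\partial_tL$.

The identities (2.2) follow from (2.1), and they show that $\mathcal X$ is preserved. The remaining claims follow from the Lax equation and the skew-symmetry of $P$. ∎

From now on the subscript in $U_k$ always refers to the hierarchy, and the initial datum is written $U(0)$.

**Lemma 2.2 (Resolvent).** *Let $z\in\mathbb C_+$ and $\sigma\in\mathbb R$. The operator $x+2\sigma L$ is self-adjoint, and $(x+2\sigma L-z)^{-1}$ maps $H^\infty$ into $\mathcal X$. If $f$ is a linear wave and $t_1\in\mathbb R$, then*

$$\big(x+2(t_1-t)L_{U(t)}-z\big)^{-1}f(t)$$

*is a linear wave.*

*Proof.* The operator $x+2\sigma D=e^{i\sigma D^2}xe^{-i\sigma D^2}$ is self-adjoint, and $U\Pi U^*$ is bounded and symmetric.

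Let $R$ be the resolvent. Conjugating $R$ by the translation by $h$ gives $(x+h+2\sigma L_{U(\cdot+h)}-z)^{-1}$, which is smooth in $h$ in operator norm. Thus $R$ is bounded on every $H^s$, $s\in\mathbb N$, locally uniformly in all parameters. Moreover $xRf=f+zRf-2\sigma LRf\in H^\infty$.

By the resolvent identity, $Rf$ is differentiable in the parameters with values in $H^\infty$. For $A=x+2(t_1-t)L$, Proposition 2.1 gives $\partial_tA=[P,A]$ on $\mathcal X$. Hence $\partial_tR=-R[P,A]R=[P,R]$. ∎

The next identities are needed only for the construction.

**Lemma 2.3.** *For linear waves $f,g$,*

$$\partial_x\Pi(f^*g)=i\Pi(f^*U)\Pi(U^*g)+i\Pi\big(f^*Lg-(Lf)^*g\big),\tag{2.4}$$

$$(\partial_t-i\partial_{xx})\Pi(f^*g)=2\Pi(f^*U)\,\partial_x\Pi(U^*g)-2\partial_x\Pi\big((Lf)^*g\big).\tag{2.5}$$

*Proof.* Split $U^*f=\alpha_++\alpha_-$ and $U^*g=\gamma_++\gamma_-$ into positive and negative frequencies. Then $f'=i(Lf+U\alpha_+)$ and $\partial_tf=if''+2U\alpha_+'$, and similarly for $g$. Substitution gives

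$$(f^*g)'=i\big(f^*Lg-(Lf)^*g+\alpha_-^*\gamma_+-\alpha_+^*\gamma_-\big),$$

$$(\partial_t-i\partial_{xx})(f^*g)=-2\big((Lf)^*g\big)'+2\alpha_-^*\gamma_+'-2\alpha_+^*\gamma_-'.$$

Apply $\Pi$. It annihilates the last term of each line, and $\alpha_-^*=\Pi(f^*U)$ is chiral. ∎

## 3. Tau function for the nonlinear variables

In Sections 3 and 4, $U$ is a smooth solution on $[0,T)$ with $T<\infty$. Implicit constants may depend on $U(0)$ and on the indices involved, but not on $t$ or $z=x+iy$.

### 3.1. Riccati system

For **all** $t\in\mathbb R$ and $z\in\mathbb C_+$, define the $N\times N$ matrices

$$G_{jk}(t,z)=\frac1{2\pi i}\,U_j(0)^\dagger\big(x+2tL_{U(0)}-z\big)^{-1}U_k(0),\qquad j,k\ge0.$$

Self-adjointness gives

$$|G_{jk}|\lesssim\frac1y,\qquad0\le\operatorname{Re}\operatorname{tr}G_{00}\le\frac{M(U)}{2\pi y}.\tag{3.1}$$

By Lemma 2.2, the pairing $U_j(t)^\dagger(x+2(t_1-t)L_{U(t)}-z)^{-1}U_k(t)$ is constant in $t$. Comparing $t=0$ with $t=t_1$ shows that

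$$G_{jk}(t,\cdot)=\Pi\big(U_j(t)^*U_k(t)\big)\qquad\text{for }0\le t<T.\tag{3.2}$$

Set $\partial_1=-i\partial_z$ and $\partial_2=i\partial_t$. On the real axis, $\partial_1=D$.

**Lemma 3.1.** *For $n=1,2$,*

$$\partial_nG_{jk}=G_{j,k+n}-G_{j+n,k}+\sum_{j'+k'=n-1}G_{jk'}G_{j'k}\quad\text{on }\mathbb R\times\mathbb C_+,\tag{3.3}$$

$$\partial_nU_k=U_{k+n}+\sum_{j'+k'=n-1}U_{k'}G_{j'k}\quad\text{on }[0,T)\times\mathbb R.\tag{3.4}$$

*Proof.* Take $L$ and $U_k$ at time $0$, and let $R=(x+2tL-z)^{-1}$. On $H^\infty$ we have $[L^n,R]=R[x,L^n]R$. By (2.2), this reads

$$i\,nRL^{n-1}R=L^nR-RL^n+\frac i{2\pi}\sum_{j'+k'=n-1}RU_{k'}U_{j'}^\dagger R.$$

Since $\partial_zR=R^2$ and $\partial_tR=-2RLR$, the left side equals $-\partial_nR$. Taking matrix elements gives (3.3).

For $n=1$, (3.4) is the definition of $U_{k+1}$. Using it twice,

$$i\partial_tU_k=D^2U_k-2UDG_{0k}=U_{k+2}+U_1G_{0k}+U\big(G_{0,k+1}+G_{00}G_{0k}-DG_{0k}\big).$$

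The last bracket equals $G_{1k}$ by (3.3). ∎

By (3.3), the $G_{jk}$ are smooth and $\partial_2\operatorname{tr}G_{00}=\partial_1\operatorname{tr}(G_{01}+G_{10})$. Hence there is a smooth *nonvanishing* function $\tau$ on $\mathbb R\times\mathbb C_+$, holomorphic in $z$, such that

$$\partial_n\log\tau=-\sum_{j'+k'=n-1}\operatorname{tr}G_{j'k'},\qquad n=1,2.\tag{3.5}$$

In particular, $\partial_y\log|\tau|=\operatorname{Re}\operatorname{tr}G_{00}$. With (3.1), this gives

$$y^{M(U)/2\pi}\,|\tau(t,x+i)|\le|\tau(t,x+iy)|\le|\tau(t,x+i)|,\qquad0<y\le1.\tag{3.6}$$

### 3.2. Smoothness up to the boundary

Regard $(G_{jk})$ as one infinite scalar matrix $(G_{\alpha\gamma})$. Its indices are pairs $\alpha=(j,\iota)$ with $j\ge0$ and $1\le\iota\le N$. Write $\alpha+n=(j+n,\iota)$, and give $\alpha$ the weight $j+\frac12$.

For tuples $I,J$ of indices of equal length, let $\Delta_{I,J}=\det(G_{\alpha\gamma})_{\alpha\in I,\gamma\in J}$. The empty minor is $1$. The *weight* of a minor is the sum of the weights of all its row and column indices.

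**Proposition 3.2.** *Each $\tau\Delta_{I,J}$ extends smoothly to $\mathbb R\times\overline{\mathbb C_+}$, and*

$$|\partial_t^k\partial_z^l(\tau\Delta_{I,J})(t,x+iy)|\lesssim|\tau(t,x+i)|,\qquad0\le y\le1.\tag{3.7}$$

*For each $k,l$ there is $k_*$ such that, on $[0,T)\times\mathbb R$,*

$$|\partial_t^k\partial_x^l(\tau U)(t,x)|\lesssim|\tau(t,x+i)|\sum_{j\le k_*}|U_j(t,x)|.\tag{3.8}$$

*In particular, $\tau U$ extends smoothly to $[0,T]\times\mathbb R$.*

*Proof.* **Step 1: a linear system.** We claim that

$$\tau^{-1}\partial_n(\tau\Delta_{I,J})=\sum_{\gamma\in J}\Delta_{I,J[\gamma\to\gamma+n]}-\sum_{\alpha\in I}\Delta_{I[\alpha\to\alpha+n],J}-\sum_{j'+k'=n-1}\sum_{\iota=1}^N\Delta_{((j',\iota),I),((k',\iota),J)},\tag{3.9}$$

where the square brackets indicate the replacement of one index.

Differentiate the determinant by (3.3). The linear terms give the first two sums. The quadratic terms and (3.5) give the third, by the expansion of a bordered determinant:

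$$\Delta_{(\alpha',I),(\gamma',J)}=G_{\alpha'\gamma'}\Delta_{I,J}-\sum_{\alpha\in I,\gamma\in J}\operatorname{cof}_{\alpha\gamma}\,G_{\alpha\gamma'}G_{\alpha'\gamma}.$$

Every minor on the right of (3.9) has weight $n$ more than $\Delta_{I,J}$.

**Step 2: the size of a minor.** A nonzero minor has distinct rows and distinct columns. There are only $N$ indices of each weight, so $r$ distinct indices have total weight at least $r^2/(2N)$. A nonzero minor of weight $w$ thus has size at most $\sqrt{Nw}$.

Let $F=\tau\Delta_{I,J}$, where the minor has weight $w$. By (3.9), (3.1) and (3.6),

$$|\partial_z^lF(t,x+iy)|\lesssim_l|\tau(t,x+i)|\,y^{-\sqrt{N(w+l)}},\qquad0<y\le1.$$

Choose $l$ with $\sqrt{N(w+l)}\le l-1$. Taylor's formula on the segment from $x+i$ to $x+iy$ gives

$$|F(t,x+iy)|\le\sum_{l'<l}|\partial_z^{l'}F(t,x+i)|+\int_y^1\eta^{\,l-1}|\partial_z^lF(t,x+i\eta)|\,d\eta\lesssim|\tau(t,x+i)|.$$

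By (3.9), every derivative of $F$ is a finite combination of functions of the same kind. This proves (3.7), and with it the smooth extension.

**Step 3: the numerator.** Fix one of the $d$ rows. Adjoin to $(G_{\alpha\gamma})$ an extra row $\star$, whose entry in column $(k,\iota)$ is the $\iota$-th entry of the chosen row of $U_k$.

By (3.4), this row obeys (3.3) with the convention that row $\star+n$ is zero. Hence (3.9) holds on $[0,T)\times\mathbb R$ for minors containing $\star$. Every derivative of an entry of $\tau U$ is therefore a finite combination of such minors multiplied by $\tau$. Expanding them along $\star$ and using (3.7) gives (3.8).

By (2.3), all space-time derivatives of $\tau U$ are bounded in $L^2_{\rm loc}(dx)$, uniformly for $t<T$. The last claim follows by Sobolev embedding. ∎

## 4. Pole dynamics

### 4.1. Real zeros of the tau function

By the spectral theorem,

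$$G_{00}(t,z)=\frac1{2\pi i}\int\frac{d\mu_t(x)}{x-z}$$

for a nonnegative $N\times N$ matrix measure $\mu_t$ of total trace $M(U)$. Its Poisson integral $G_{00}+G_{00}^*$ is continuous in $t$, so $t\mapsto\mu_t$ is vaguely continuous. By (3.2), $d\mu_t=U^*U\,dx$ for $0\le t<T$.

**Lemma 4.1.** *For $t,a\in\mathbb R$, the matrix $Q=\mu_t(\{a\})/2\pi$ is an orthogonal projection. The function $\tau(t,\cdot)$ vanishes at $a$ to order exactly $\operatorname{rank}Q\le N$.*

*Proof.* At $z=a+iy$, dominated convergence gives $yG_{00}\to Q$ and $y^2\partial_1G_{00}\to Q$ as $y\to0$. Multiply the identity

$$\partial_1G_{00}=G_{01}-G_{10}+G_{00}^2$$

by $y^2$ and use (3.1). In the limit $Q=Q^2$. Also $Q$ is Hermitian.

Next, $y\,\partial_y\log|\tau(t,a+iy)|\to\operatorname{tr}Q$, so $|\tau(t,a+iy)|=y^{\operatorname{rank}Q+o(1)}$. Since $\tau$ is smooth up to the boundary and $\partial_y\tau=i\partial_x\tau$, its order of vanishing in $x$ is $\operatorname{rank}Q$. ∎

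Let $S$ be the set of real zeros of $\tau(T,\cdot)$. For $a\in S$, let $Q_a$ be the projection above and $m_a$ its rank. Then $2\pi\sum m_a\le M(U)$, so $S$ is finite. For $0\le t<T$, the function $\tau(t,\cdot)$ has no real zeros.

**Lemma 4.2.** *Let $\delta>0$ and $\Omega=\{x:\operatorname{dist}(x,S)\ge\delta\}$. All space-time derivatives of $U$ are bounded in $L^2(\Omega)$, uniformly for $0\le t<T$.*

*Proof.* By (3.7), (3.8) and (2.3), it suffices to show that $|\tau(t,x)|\gtrsim|\tau(t,x+i)|$ on $[0,T]\times\Omega$. For bounded $x$ this follows from compactness.

By (3.7), we can fix $y_0\in(0,1)$ such that

$$|\tau(t,x)-\tau(t,x+iy_0)|\le\tfrac14|\tau(t,x+i)|.$$

For each $t$, the function $G_{00}(t,x+iy)$ tends to $0$ as $|x|\to\infty$, uniformly for $y_0\le y\le1$. The convergence is uniform for $t\in[0,T]$, because $\partial_tG_{00}$ is bounded in this strip. Integrating $\partial_y\log|\tau|$, we get $|\tau(t,x+iy_0)|\ge\frac12|\tau(t,x+i)|$ for large $|x|$. ∎

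For $a\in S$, fact (A) gives a factorization

$$\tau=e\,p\quad\text{near }(T,a)\text{ in }\mathbb R^2,\qquad p(T,x)=(x-a)^m,\quad m=m_a.\tag{4.1}$$

**Lemma 4.3 (Quantization).** *For $t<T$ near $T$, the roots of $p(t,\cdot)$ can be labelled so that each has an asymptotic expansion in powers of $(T-t)^{1/\kappa}$, for some integer $\kappa$. Each root either satisfies (1.3), or has imaginary part $O((T-t)^K)$ for all $K$.*

*Proof.* **Step 1: a two-sided bound.** We show that on both sides of $T$, every root $z$ of $p(t,\cdot)$ satisfies

$$\operatorname{Im}z\le C_K|t-T|^K\quad\text{for all }K.\tag{4.2}$$

Let $e_K$ be the Taylor polynomial of $e$ of degree $K$ at $(T,a)$. The function $\tau-e_Kp$ is holomorphic in $z$ and smooth up to the real axis. By (4.1), its derivatives of order at most $K$ vanish at $(T,a)$.

A root $z\in\mathbb C_+$ has $|z-a|\lesssim|t-T|^{1/m}$ by (B). Together with (3.6), this gives

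$$(\operatorname{Im}z)^{M(U)/2\pi}\lesssim|\tau(t,z)|\lesssim_K|t-T|^{(K+1)/m}.$$

As $K$ is arbitrary, (4.2) follows.

**Step 2: the Puiseux series.** Let $\hat p(s,x)$ be the Taylor series of $p$ in $s=T-t$. By (C),

$$\hat p(\sigma^\kappa,x)=\prod_{j=1}^m\big(x-\zeta_j(\sigma)\big),\qquad\zeta_j\in\mathbb C[[\sigma]].$$

Let $\omega^{2\kappa}=1$ and $\varrho>0$, so that $s=(\omega\varrho)^\kappa$ is real. By Borel's lemma and (B), the roots of $p$ at this value of $s$ can be labelled so as to have the asymptotic expansions $\zeta_j(\omega\varrho)$ as $\varrho\to0$. The choice $\omega=1$ gives the labelling in the statement. By (4.2), each real series $\operatorname{Im}\zeta_j(\omega\varrho)$ is zero or has a negative leading coefficient.

Write $\zeta_j=\sum_lc_l\sigma^l$. Call $l$ *real* if $c_l\omega^l\in\mathbb R$ for all $\omega$. In that case either $c_l=0$, or $c_l\in\mathbb R$ and $\kappa\mid l$. If every $l$ is real, the imaginary part of the root vanishes to infinite order.

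Otherwise let $l$ be the first index that is not real. The numbers $\operatorname{Im}(c_l\omega^l)$ are all nonpositive and not all zero. Hence $\sum_\omega\omega^l\ne0$, which forces $l=2\kappa k$. It follows that $\operatorname{Im}c_l<0$, and $k\ge1$ because $c_0=a$. The earlier terms, together with $(\operatorname{Re}c_l)s^{2k}$, form a real polynomial in $s$. This is (1.3). ∎

### 4.2. Proof of Theorem 1.1

**Step 1: decomposition.** Fix $a\in S$. By Proposition 3.2, we can extend $\tau U$ smoothly past $t=T$. Divide $\tau U/e$ by $p$, using (A). For $t<T$ near $(T,a)$ this gives

$$U=h+\frac rp,\qquad\deg_xr<m,$$

with $h$ and $r$ smooth. Define $B_a=r/p$ for all $x\in\mathbb R$. For $t<T$ close to $T$, the roots of $p$ are near $a$, and they are not real because $\tau(t,\cdot)$ has no real zeros.

By Fatou's lemma, $r(T,x)/(x-a)^m$ is square integrable near $a$, so $r(T,\cdot)=0$. Away from $a$, therefore, $B_a$ is smooth up to $t=T$, vanishes at $t=T$, and has all derivatives $O(1/|x-a|)$.

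Put $W=U-\sum_aB_a$. It is smooth near each point $(T,a)$. With Lemma 4.2, all its space-time derivatives are bounded in $L^2(\mathbb R)$. Hence $W\in C^\infty([T_1,T];H^\infty)$. Since $U$ blows up, $S$ is nonempty.

Each $B_a$ is bounded in $L^2$ and tends to $0$ in $L^2$ outside any neighborhood of $a$. Test the vague convergence $U^*U\,dx\to\mu_T$ against cutoffs shrinking to $a$. We obtain

$$\int B_a^*B_a\,dx\to2\pi Q_a.\tag{4.3}$$

The cross terms in $\|W+\sum_aB_a\|_{L^2}^2$ tend to zero, and (1) follows.

**Step 2: the poles.** Let $z_j$ be the roots of $p$, labelled as in Lemma 4.3. By (3.2), (3.5) and (4.1),

$$|U|^2=2\operatorname{Re}\frac{i\tau'}\tau=-\sum_{j=1}^m\frac{2\operatorname{Im}z_j}{|x-z_j|^2}+O(1)$$

near $(T,a)$. Integrate over $|x-a|<\delta$. The left side gives $2\pi m+O(\delta)+o(1)$. A root in the lower half-plane contributes $2\pi+o(1)$ to the right side, and a root in the upper half-plane contributes $-2\pi+o(1)$. So all roots lie in the lower half-plane for $t$ near $T$. This proves (1.2), and Lemma 4.3 gives the dichotomy in (3).

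**Step 3: the profile.** Consider the Malmquist–Takenaka functions

$$e_j(x)=\frac{\sqrt{2\lambda_j}}{x-z_j}\prod_{l<j}\frac{x-\bar z_l}{x-z_l}.$$

We have $\|e_j\|_{L^2}^2=2\pi$. For $l>j$, the function $e_l\overline{e_j}$ extends holomorphically to $\mathbb C_+$ with quadratic decay, so $e_l\perp e_j$. Thus the $e_j$ form an orthogonal basis of $\{r/p:\deg r<m\}$.

Expanding $B_a$ in this basis gives (1.1), and (4.3) becomes $\sum_jv_j^*v_j\to Q_a$. If $d=1$, let $v$ be the $m\times N$ matrix with rows $v_j$. Then $v^*v$ tends to a projection of rank $m$, so $vv^*\to I_m$. This proves (2).

Suppose now that all poles at $a$ are quantized. We have

$$r=\sum_j\sqrt{2\lambda_j}\,v_j\prod_{l<j}(x-\bar z_l)\prod_{l>j}(x-z_l).$$

The coefficient matrix of the $m$ polynomials on the right has determinant $\pm\prod_{j<l}(\bar z_j-z_l)$. This is seen by evaluating them at $\bar z_1,\dots,\bar z_m$ when these points are distinct.

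Since $|\bar z_j-z_l|\ge\lambda_j$, Cramer's rule shows that $v_j$ has an asymptotic Laurent expansion in $(T-t)^{1/\kappa}$. It is bounded, so it converges. This completes (3).

**Step 4: norms.** The bound $|\partial_x^se_j|\lesssim\lambda_{\min}^{-s}|e_j|$ gives the upper bound in (4). By (1.2), $\|U\|_{L^\infty}^2\gtrsim\lambda_{\min}^{-1}$. The Gagliardo–Nirenberg inequality and mass conservation give the lower bound. ∎

## 5. Construction of bubble trees

Adding zero rows and columns to a solution gives a solution. We may therefore take $d=1$ and $N=m$. In this section the blow-up time is $t=0$.

### 5.1. Dressing a regular solution

**Lemma 5.1.** *Let $c:\mathbb R\to\mathbb C^{1\times m}$ satisfy $\hat c\in C_c^\infty$. On some interval $[-t_0,t_0]$ there are a smooth solution $V$ and a linear wave $Y$ of $V$ with $V(0)=xc$ and $Y(0)=c$. Their Fourier supports are bounded below uniformly in $t$. Moreover $Y(t)\in\mathcal X$ and*

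$$xY-2tL_VY=V.\tag{5.1}$$

*Proof.* We adapt the energy argument of [5]. After a Galilean boost of both functions, we may assume for the existence part that the data are chiral. The row $\mathbf V=(V,Y)$ must solve

$$\partial_t\mathbf V=i\mathbf V''+2V\partial_x\Pi(V^*\mathbf V).$$

For chiral $\mathbf V$ and integers $s\ge2$, we claim that

$$\big|\operatorname{Re}\langle\partial_x^s[V\partial_x\Pi(V^*\mathbf V)],\partial_x^s\mathbf V\rangle_{L^2}\big|\lesssim_s\|\mathbf V\|_{H^2}^2\|\mathbf V\|_{H^s}^2.$$

The Leibniz rule produces terms $\partial_x^{s_1}V\,\Pi(\partial_x^{s_2}V^*\,\partial_x^{s_3}\mathbf V)$ with $s_1+s_2+s_3=s+1$ and $s_1\le s$.

- If $s_2,s_3\le s$, Young's inequality in Fourier space bounds the $L^2$ norm by $C\|\langle\xi\rangle\widehat{\mathbf V}\|_{L^1}^2\|\mathbf V\|_{H^s}$.
- If $s_2=s+1$, the projection $\Pi$ forces the frequency of $V^*$ to be at most that of $\mathbf V$ in absolute value. One derivative can be moved, and the same bound holds.
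- If $s_3=s+1$, put $h=V^*\partial_x^s\mathbf V$. The pairing equals $\langle\Pi h',h\rangle-\langle\Pi((V')^*\partial_x^s\mathbf V),h\rangle$. Its first term is purely imaginary, and the second obeys the claimed bound.

Truncate the nonlinearity by $\mathbf 1_{[0,n]}(D)$. The truncated flows conserve the $L^2$ norm. By the claim, they are bounded in every $H^s$ on one interval independent of $n$ and $s$. A subsequence converges weakly in $H^s$ and locally uniformly, and its limit is the required chiral solution.

By Lemma 2.2, $(x-2tL_V-i)^{-1}(V-iY)$ is a linear wave with values in $\mathcal X$. It equals $c$ at $t=0$. Linear waves conserve the $L^2$ norm, so it coincides with $Y$. This is (5.1). ∎

Let $\Lambda$ be a Hermitian $m\times m$ matrix. Define

$$b=2tY,\qquad E=x-t\Lambda+i\Pi(b^*b),\qquad\psi=I+\Pi(b^*V),\qquad\phi=I-\Pi(V^*b).$$

By (2.1), on the real axis,

$$E-E^*=ib^*b,\qquad\psi^*-\phi=V^*b.\tag{5.2}$$

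**Proposition 5.2 (Dressing).** *Suppose that $E(t,x)$ is invertible for all $x\in\mathbb R$ and $t\in[-t_1,0)$. Then*

$$U=V-ibE^{-1}\psi$$

*is a smooth solution of (MCM) on $[-t_1,0)$ whose Fourier support is bounded below. Moreover,*

$$\operatorname{tr}\Pi(U^*U)=\operatorname{tr}\Pi(V^*V)+i\partial_x\log\det E.\tag{5.3}$$

*Proof.* Put $\Psi=E^{-1}\psi$, $G=\Pi(V^*V)$ and $\widetilde G=G+i\phi\Psi$.

**Step 1: the potential.** In $\mathbb C_+$ we have $\operatorname{Im}E\ge\operatorname{Im}z$ and $E=z+O(1)$. So $\Psi$ is holomorphic there, smooth up to the boundary, and $O(1/|z|)$ together with its derivatives. Thus $\Psi\in H^\infty_+$. This gives the regularity of $U$ and the claim on its Fourier support.

By (5.2) and $\psi=E\Psi$,

$$-iV^*b\Psi=i\phi\Psi-i\Psi^*E^*\Psi,\qquad\Psi^*b^*b\Psi=-i\Psi^*(E-E^*)\Psi.$$

Adding $V^*V$, the first expression, its adjoint, and the second expression, we find $U^*U=\widetilde G+\widetilde G^*$. Hence $\Pi(U^*U)=\widetilde G$.

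**Step 2: equations for $b$, $E$ and $\psi$.** By (5.1), $L_Vb=\frac x{2t}b-V$. Since $Y$ is a linear wave,

$$b'=\frac{ix}{2t}b-iV\phi,\qquad(\partial_t-i\partial_{xx})b=\frac bt-2V\phi'.\tag{5.4}$$

By (2.4),

$$E'=I-\Pi(b^*V)\Pi(V^*b)+\Pi(b^*V)-\Pi(V^*b)=\psi\phi.$$

Thus $\operatorname{tr}\phi\Psi=\operatorname{tr}E^{-1}E'$, which proves (5.3).

Let $\mathcal D=\partial_t-i\partial_{xx}+\frac xt\partial_x$. Apply (2.5) with $f=Y$, and use $\partial_x\Pi(xF)=\partial_x(x\Pi F)$. For every linear wave $g$ of $V$, we get

$$\mathcal D\,\Pi(b^*g)=2\psi\,\partial_x\Pi(V^*g).$$

The choices $g=V$ and $g=Y$ give

$$\mathcal D\psi=2\psi G',\qquad\mathcal DE=\frac Et-2i\psi\phi'.$$

**Step 3: the equation for $U$.** Insert these formulas into $\mathcal D\psi=(\mathcal DE)\Psi+E\,\mathcal D\Psi-2iE'\Psi'$. The result is

$$\mathcal D\Psi=-\frac\Psi t+2\Psi\widetilde G'.$$

With (5.4), it follows that

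$$(\partial_t-i\partial_{xx})(b\Psi)=\frac{b\Psi}t+b\,\mathcal D\Psi-2V(\phi\Psi)'=2b\Psi\widetilde G'-2V(\phi\Psi)'.$$

Since $(\partial_t-i\partial_{xx})V=2VG'$, we conclude that $(\partial_t-i\partial_{xx})U=2U\widetilde G'$. By Step 1, this is (MCM). ∎

### 5.2. Normal form for the poles

In this subsection, functions are replaced by their formal Taylor series at $(t,x)=(0,0)$.

**Lemma 5.3.** *The Weierstrass polynomial of $\det E$ is*

$$\det\Big(x-H(t)+\frac i2\beta(t)^*\beta(t)\Big),$$

*where $H$ is a Hermitian matrix series, $\beta$ is a row series, and both vanish at $t=0$.*

*Proof.* For $F=\sum_lF_l(t)x^l$ and a matrix series $Z(t)=O(t)$, write $F[Z]=\sum_lF_lZ^l$. Since $\Pi(b^*b)=O(t^2)$, the equation

$$Z=t\Lambda-i\,\Pi(b^*b)[Z]\tag{5.5}$$

determines $Z$ recursively. It says that $E[Z]=0$. Hence $E=\widetilde E\,(x-Z)$ with $\widetilde E|_{t=0}=I$, and the Weierstrass polynomial is $\det(x-Z)$.

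By (5.2), we can write

$$E(t,x)-E(t,\tilde x)^*-ib(t,\tilde x)^*b(t,x)=(x-\tilde x)\sum_{j,l}\tilde x^j\,\mathcal K_{jl}(t)\,x^l.$$

Here $\mathcal K_{jl}^*=\mathcal K_{lj}$, and the sum equals $I+O(t^2)$. In this identity, replace every monomial $\tilde x^jFx^l$ by $(Z^*)^jFZ^l$. We obtain

$$-ib[Z]^*b[Z]=\Gamma Z-Z^*\Gamma,\qquad\Gamma=\sum_{j,l}(Z^*)^j\mathcal K_{jl}Z^l.$$

The series $\Gamma$ is Hermitian and equals $I+O(t^2)$, so the binomial series defines $\Gamma^{\pm1/2}$. Let $H$ be the Hermitian part of $\Gamma^{1/2}Z\Gamma^{-1/2}$, and let $\beta=b[Z]\Gamma^{-1/2}$. Then

$$\Gamma^{1/2}Z\Gamma^{-1/2}=H-\frac i2\beta^*\beta.\qquad∎$$

We now apply this construction to the parameters $(\varepsilon c,\varepsilon^2\Lambda)$, where $c$ ranges over a finite-dimensional real space.

The Taylor coefficients of $b$ and $\Pi(b^*b)$ are found by differentiating the evolution equations at $t=0$. They are therefore real polynomials in $\varepsilon c$. Put $\underline c(t)=e^{it\partial_{xx}}c$. As the nonlinearity is cubic, we have, coefficient by coefficient,

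$$b=2\varepsilon t\,\underline c+O(\varepsilon^3),\qquad\Pi(b^*b)=4\varepsilon^2t^2\,\Pi(\underline c^*\underline c)+O(\varepsilon^4).$$

The proof of Lemma 5.3 then gives $Z=O(\varepsilon^2)$ and $\Gamma=I+O(\varepsilon^2)$, with all coefficients polynomial in $(\varepsilon,c,\Lambda)$.

Fix $n\ge2$. Let $\mathcal J$ be the real vector space of pairs consisting of a Hermitian matrix polynomial and a row polynomial in $t$, both of degree at most $n$ and vanishing at $t=0$. We have shown that

$$\Phi_\varepsilon(c,\Lambda)=(\varepsilon^{-2}H,\ \varepsilon^{-1}\beta)\bmod t^{n+1}\ \in\mathcal J$$

is polynomial in $(\varepsilon,c,\Lambda)$. By (5.5),

$$\Phi_0(c,\Lambda)=\Big(t\Lambda+4t^2\operatorname{Im}\Pi(\underline c^*\underline c)(t,0),\ \ 2t\,\underline c(t,0)\Big)\bmod t^{n+1}.\tag{5.6}$$

The proof of the next lemma is postponed to Section 6.

**Lemma 5.4.** *There is a finite-dimensional real space of rows $c$ with $\hat c\in C_c^\infty$, and an element $c^0$ of it, with the following property. For every Hermitian $\Lambda$, we have $\Phi_0(c^0,\Lambda)=(t\Lambda,0)$, and the differential of $\Phi_0$ at $(c^0,\Lambda)$ maps onto $\mathcal J$.*

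### 5.3. Proof of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2 assuming Lemma 5.4.* **Step 1: the target.** Let $\beta_\circ(t)$ be the row with entries $\sqrt{2\ell_j}\,t^{k_j}$. Let $H_\circ(t)$ be the Hermitian matrix with diagonal entries $q_j(-t)$ and with entries $\frac i2(\beta_\circ^*\beta_\circ)_{jl}$ for $j>l$.

Then $H_\circ-\frac i2\beta_\circ^*\beta_\circ$ is upper triangular, as in Livšic's triangular model. Its eigenvalues are

$$z_j^\circ(t)=q_j(-t)-i\ell_jt^{2k_j}.$$

Choose $n\ge mK$ larger than the degrees of $H_\circ$ and $\beta_\circ$.

**Step 2: the parameters.** Consider the equation

$$\Phi_\varepsilon(c,\Lambda)=\big(\varepsilon^{-4}H_\circ(\varepsilon^4t),\ \varepsilon^{-2}\beta_\circ(\varepsilon^4t)\big).$$

The right side is polynomial in $\varepsilon$ and equals $(t\,\partial_tH_\circ(0),0)$ at $\varepsilon=0$. By Lemma 5.4 and the implicit function theorem, for every small $\varepsilon>0$ there is a solution $(c,\Lambda)$ close to $(c^0,\partial_tH_\circ(0))$. For these parameters,

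$$H-\tfrac i2\beta^*\beta=\varepsilon^{-2}\big(H_\circ-\tfrac i2\beta_\circ^*\beta_\circ\big)(\varepsilon^4t)+O(t^{n+1}).$$

Fix such an $\varepsilon$ and apply (A) to $\det E$. By Lemma 5.3 and (B), the roots of the resulting polynomial are

$$\varepsilon^{-2}z_j^\circ(\varepsilon^4t)+O(|t|^K).\tag{5.7}$$

Since $K>2\max k_j$, they are not real for small $t<0$. Away from $x=0$, the matrix $E=x+O(t)$ is invertible for small $t$. Proposition 5.2 thus gives a smooth solution $U$ on some interval $[-t_1,0)$.

**Step 3: the singularity.** Let $\tau$ be the tau function of $U$. By (3.5) and (5.3), for $t<0$,

$$\frac{\tau(t,z)}{\det E(t,z)}=\frac{\tau(t,i)}{\det E(t,i)}\exp\Big(-i\int_i^z\operatorname{tr}\Pi(V^*V)(t,\zeta)\,d\zeta\Big).$$

The right side is smooth and nonvanishing up to $t=0$ and up to the real axis. As $\det E(0,x)=x^m$, we get $S=\{0\}$ and $m_0=m$. By Lemma 4.1, the mass concentrates at $0$, so $U$ blows up.

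The Taylor series of $\tau$ and $\det E$ have the same Weierstrass polynomial. By (B), the poles of $U$ satisfy (5.7).

For $x\ne0$ we have $U(t,x)\to V(0,x)=\varepsilon xc(x)$ as $t\to0$. Theorem 1.1(1) gives $M(U)=2\pi m+O(\varepsilon^2)$. The scaling symmetry with $\lambda=\varepsilon^2$ turns (5.7) into $z_j^\circ(t)+O(|t|^K)$. Finally, translate in time. The Fourier support is bounded below, so a boost makes the solution chiral. ∎

*Proof of Corollary 1.3.* Apply Theorem 1.2 with $m=N$ and $q_j=0$. By Theorem 1.1, the $v_j$ converge to an orthonormal basis. After multiplying $U$ on the right by a unitary matrix, we may assume that this is the standard basis.

For $l<j$ we have $|z_l|=o(\lambda_j)$. At $x=\lambda_jy$ with $y\ne0$, it follows that

$$\Big|\frac{x-\bar z_l}{x-z_l}-1\Big|=\frac{2|\operatorname{Im}z_l|}{|x-z_l|}\to0.$$

By dominated convergence, the products in (1.1) may be replaced by $1$, with an error $o(1)$ in $L^2$. The poles may likewise be replaced by $-i\ell_j(T-t)^{2k_j}$. The last assertion follows from (4.3) and $m_a\le N$. ∎

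## 6. Jet computation

In this section we prove Lemma 5.4. Let $\mathcal F$ be the space of rows

$$f(t)=\int_0^\infty e^{-it\omega}h(\omega)\,d\omega,\qquad h\in C_c^\infty\big((0,\infty);\mathbb C^{1\times m}\big).$$

It is stable under multiplication by $t$ and under right multiplication by constant matrices. Its elements realize every finite jet at $t=0$, since finitely many moments of $h$ can be prescribed.

**Step 1: time traces.** Given $f_\pm\in\mathcal F$ with densities $h_\pm$, define $c$ by

$$\hat c(\xi)=4\pi|\xi|\,h_\pm(\xi^2)\quad\text{for }\pm\xi>0,$$

where $\hat c(\xi)=\int c\,e^{-ix\xi}dx$. Then $\underline c(t,0)=f_++f_-$. Moreover,

$$\Pi(\underline c^*\underline c)(t,0)=\frac1{4\pi^2}\iint_{\xi<\eta}e^{it(\xi^2-\eta^2)}\hat c(\xi)^*\hat c(\eta)\,d\xi\,d\eta=(1-\Pi)(f_+^*f_+)+\Pi(f_-^*f_-)+f_-^*f_+.$$

On the right, $\Pi$ acts in the variable $t$. The three terms come from the regions $0<\xi<\eta$, $\xi<\eta<0$ and $\xi<0<\eta$.

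Write $\Pi=\frac12(1+i\mathcal H)$, where $\mathcal HF(t)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{F(t')}{t-t'}dt'$. Then (5.6) becomes

$$\Phi_0=\Big(t\Lambda+2t^2\mathcal H(f_-^*f_--f_+^*f_+)+4t^2\operatorname{Im}(f_-^*f_+),\ \ 2t(f_++f_-)\Big)\bmod t^{n+1}.$$

**Step 2: the base point.** Let $\varphi\ne0$ be a scalar function of the same form as the elements of $\mathcal F$. Let $c^0$ correspond to

$$f_+=f_-=f^0:=t^n\varphi(t)\,\big(e^{-it},e^{-2it},\dots,e^{-imt}\big)\in\mathcal F.$$

Then $\Phi_0(c^0,\Lambda)=(t\Lambda,0)$.

**Step 3: surjectivity.** Varying $f_-$ in the direction $f\in\mathcal F$ changes the second component by $2tf\bmod t^{n+1}$, which is arbitrary. Varying $\Lambda$ changes only the coefficient of $t$ in the first component. It remains to reach the coefficients of $t^2,\dots,t^n$ in the first component without changing anything else.

Take $f\in t^n\mathcal F$. The second component is unchanged modulo $t^{n+1}$, and the first changes to first order by

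$$-\frac2\pi\sum_{l=0}^{n-2}t^{l+2}\int\frac{(f^*f^0+(f^0)^*f)(t')}{(t')^{l+1}}\,dt'.$$

Suppose that these variations do not fill the required space. Then there are Hermitian matrices $A_0,\dots,A_{n-2}$, not all zero, such that $A(t)=\sum_lA_lt^{-l-1}$ satisfies

$$\operatorname{Re}\int f^0(t)A(t)f(t)^*\,dt=0\qquad\text{for all }f\in t^n\mathcal F.$$

Since $t^nA$ is a matrix polynomial, we may take $f=t^{2n}f^0A$. This gives $f^0A\equiv0$.

The function $\varphi$ is analytic and not identically zero. Hence $(e^{-it},\dots,e^{-imt})A(t)\equiv0$. Distinct exponentials are linearly independent over the rational functions, so $A=0$, a contradiction.

The differential is therefore onto $\mathcal J$. As $\mathcal J$ is finite-dimensional, it remains onto when restricted to a suitable finite-dimensional space containing $c^0$. ∎
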